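\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bone}{{\bf 1}}

\title[Pathwise uniqueness in a quadrant]{Pathwise uniqueness and its failure for obliquely reflecting Brownian motion in a quadrant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be Brownian motion in the first quadrant, started at the corner and reflected in the direction $(-a_1,1)$ on the $x$ axis and $(1,-a_2)$ on the $y$ axis. Put $\theta_i=\arctan a_i$ and suppose $\theta_1+\theta_2<\pi/2$. It is known that the Skorokhod equation for $X$ has a pathwise unique solution if $|a_1a_2|\le1$. Bass and Burdzy found non-uniqueness when $\log|a_1a_2|>\frac\pi2(a_1+a_2)>0$.

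We give a necessary and sufficient condition in all the remaining cases. If $\theta_1+\theta_2\le0$, pathwise uniqueness holds if and only if
\[\log|a_1a_2|\le\tfrac\pi2\,|a_1+a_2|.\]
If $\theta_1+\theta_2>0$, it holds if and only if the exponent for two solutions to avoid a simultaneous visit to the corner equals the exponent for one solution to avoid the corner. We deduce that in this second case neither of the known conditions is sharp at any point. Moreover, for $a_1>-a_2>0$, uniqueness holds whenever $|a_2|\le1/6$ and fails whenever $|a_2|$ exceeds an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $D=[0,\infty)^2$, with sides $\Gamma_d=[0,\infty)\times\{0\}$ and $\Gamma_u=\{0\}\times[0,\infty)$. Fix real numbers $a_1,a_2$ and put $\bv_d=(-a_1,1)$, $\bv_u=(1,-a_2)$. We study the Skorokhod equation
\begin{equation}\label{skor}
X_t=x+B_t+\bv_dM^d_t+\bv_uM^u_t,\qquad X_t\in D.
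\end{equation}
Here $B$ is a standard planar Brownian motion. The local times $M^d$ and $M^u$ are continuous, non-decreasing, start at $0$, and grow only when $X$ is on $\Gamma_d$ and $\Gamma_u$, resp. Set
\begin{equation}\label{params}
\theta_i=\arctan a_i,\qquad \alpha=\frac{\theta_1+\theta_2}{\pi/2},\qquad \beta=|a_1a_2|,\qquad \mu=\frac\pi2(a_1+a_2).
\end{equation}
Note that $\mu$ and $\alpha$ have the same sign. We always assume $\alpha<1$. This is the range in which \eqref{skor} can be solved from the corner, and in it the law of the solution is unique \cite{TW}. Our question is whether the solution is determined by $B$.

The answer is yes when $\beta<1$, by Harrison and Reiman \cite{HR} and Williams \cite{W95}, and when $\beta=1$, by Bass and Burdzy \cite{BB2}. In \cite{BB1} Bass and Burdzy showed that there is more than one solution if $0<\alpha<1$ and $\log\beta>\mu$; this is their condition $\psi>1/\alpha$. They left open the case $\alpha\le0$, $\beta>1$ and the case $\alpha>0$, $0<\log\beta\le\mu$. We know of no later result on either.

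We settle the first case explicitly: pathwise uniqueness holds if and only if $\log\beta\le|\mu|$. In the second case we prove that uniqueness is equivalent to the equality of two exponents. We use this to enlarge the region of non-uniqueness along the whole of the curve $\log\beta=\mu$, and the region of uniqueness along the whole of the curve $\beta=1$. We also show that when $a_1$ is large the transition occurs with $|a_2|$ of order one, whereas the condition of \cite{BB1} requires $|a_2|$ to be nearly equal to $a_1$. We have not found a closed formula for the transition curve when $\alpha>0$. Precise statements are in Section \ref{s-prelim}.

Several of our ideas have earlier sources. Non-uniqueness for deterministic driving paths goes back to Mandelbaum; see \cite{Ba}. We take from \cite{BB1} the observation that each round trip between the sides multiplies the distance between two nearby solutions by $\beta$, and the use of an $h$-transform to count round trips. The value $\mu$ in the second formula of \eqref{means} is equivalent to a computation made there. Chaumont and Doney \cite{CD} counted round trips to prove uniqueness for perturbed Brownian motion; see also \cite{Wa}. The harmonic functions we use are of the type used by Varadhan and Williams \cite{VW}. Conditionally independent solutions are due to Yamada and Watanabe \cite{YW}, and were studied as a two-point motion by Le Jan and Raimond \cite{LR}. The two halves of Section \ref{s-neg} are in the spirit of \cite{LY} and \cite{BS}. The renewals of Section \ref{s-renew} are made by the splitting method of \cite{AN,Nu}.

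Section \ref{s-prelim} lists the results we quote and states the theorems. Section \ref{s-pairs} contains general facts about pairs of solutions, and Section \ref{s-cross} studies round trips. The case $\alpha\le0$ is completed in Section \ref{s-neg}. Sections \ref{s-corner}--\ref{s-renew} develop the tools for $\alpha>0$, and Section \ref{s-crit} proves the criterion. It is applied in Sections \ref{s-uniq} and \ref{s-non}. Section \ref{s-index} is an index of notation.

\section{Preliminaries}\label{s-prelim}

A \emph{solution} of \eqref{skor} is required to be adapted to a filtration for which $B$ is a Brownian motion. It is \emph{strong} if it is adapted to the filtration of $B$. A \emph{pair} $(X,Y)$ consists of two solutions with the same filtration and the same $B$. For a pair we write
\begin{equation}\label{def-zeta}
\Delta=Y-X,\qquad \zeta=\inf\{t\ge0: X_t=Y_t=0\}.
\end{equation}
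\emph{Pathwise uniqueness} means that $X\equiv Y$ a.s.\ for every pair started at $(0,0)$.

We use the following known facts.
\begin{itemize}
\item[(K1)] For each $x\in D$ a solution exists and the law of $(B,X,M^d,M^u)$ is unique. Solutions are strong Markov and spend zero time on $\partial D$ \cite{TW}. In particular Brownian scaling holds.
\item[(K2)] If $\alpha\le0$, a solution does not visit $0$ at positive times. If $\alpha>0$, it hits $0$ a.s.\ from every starting point \cite{VW}.
\item[(K3)] For every continuous driving path and every $x\ne0$, the equation has exactly one solution up to the first visit to $0$. This follows by solving one-dimensional Skorokhod problems; see \cite[Section 9]{BB1}.
\item[(K4)] If $\beta\le1$, pathwise uniqueness holds \cite{HR,W95,BB2}.
\end{itemize}
By (K2) and (K3), the corner is the only starting point in question when $\alpha\le0$, and the starting point does not matter when $\alpha>0$.

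If $\beta>1$, then $a_1$ and $a_2$ are not both positive, because $\alpha<1$. Exchanging the axes if necessary, we assume in all proofs that
\[\beta>1,\qquad b:=-a_2>0.\]
Then $X^2_t\ge X^2_0+B^2_t$, and the one-dimensional Skorokhod formula gives, for $s\le t$,
\begin{equation}\label{osc}
M^d_t-M^d_s\le\sup_{s\le r\le t}(B^2_s-B^2_r),\qquad
M^u_t-M^u_s\le\sup_{s\le r\le t}(B^1_s-B^1_r)+|a_1|(M^d_t-M^d_s).
\end{equation}

Here is our first main result.

\begin{theorem}\label{T1}
Suppose $\alpha\le0$. Pathwise uniqueness holds if and only if
\[\log|a_1a_2|\le\tfrac\pi2|a_1+a_2|.\]
\end{theorem}

For $\alpha>0$ it remains to consider the region $\calR=\{(a_1,a_2): a_1>-a_2>0\}$. We will see that the law $\P_{x,y}$ of a pair started at $(x,y)$ is unique up to time $\zeta$, and that the limit
\begin{equation}\label{def-gamma}
\gamma=-\lim_{R\to\infty}\frac1{\log R}\,\log\sup_{|x|+|y|\le1}\P_{x,y}\Big(\sup_{t\le\zeta}(|X_t|+|Y_t|)\ge R\Big)
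\end{equation}
exists and lies in $[0,\alpha]$. The corresponding exponent for a single solution is $\alpha$.

\begin{theorem}\label{T2}
Suppose $(a_1,a_2)\in\calR$ and $\beta>1$. Pathwise uniqueness holds if and only if $\gamma=\alpha$.
\end{theorem}

\begin{theorem}\label{T3}
Consider parameters in $\calR$.

(i) Pathwise uniqueness fails on an open set containing $\calR\cap\{\log\beta\ge\mu\}$.

(ii) There is an absolute constant $b_0$ such that it fails whenever $|a_2|\ge b_0$.

(iii) It holds whenever $|a_2|\le1/6$.

(iv) It holds on an open set containing $\calR\cap\{\beta\le1\}$.
\end{theorem}

\begin{remark}
(i) Whenever pathwise uniqueness fails, there is no strong solution, and there is a pair started at $(0,0)$ such that a.s.\ $\sup_{s\le t}|X_s-Y_s|>0$ for every $t>0$. See Lemma \ref{canon}. Thus Theorem \ref{T3}(i) contains the main theorem of \cite{BB1}. The second solution there is built using the future of the first; ours are adapted to a common filtration.

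(ii) In $\calR$ the condition $\log\beta>\mu$ forces $a_1-|a_2|<\frac4\pi\log a_1$. Theorem \ref{T3}(ii) allows every $a_1>|a_2|$.

(iii) If $a_1$ and $a_2$ are both negative, the condition of Theorem \ref{T1} is always satisfied. In this case the deterministic problem can have several solutions as soon as $\beta>1$ \cite{BB2}.
\end{remark}

We indicate how the proofs go. On average a round trip changes $\log|X|$ by $-\mu$, while it changes $\log|\Delta|$ by $\log\beta$. When $\alpha\le0$ the corner is never revisited, and comparing these two rates decides the matter.

When $\alpha>0$, repeated visits to the corner can amplify a difference that no single excursion amplifies enough. To measure this we use a function $h$, homogeneous of degree $\alpha$, such that $h(X)$ is a martingale away from the corner. Before $\zeta$, the mean of $h(X)+h(Y)$ grows only when exactly one of the points is at the corner. Uniqueness fails precisely when this growth is polynomial in the spatial scale. To estimate the growth we write $\Delta$ in the basis $\bv_d,\bv_u$. Its coordinates pass through the four quadrants in cyclic order, and in each quadrant one of the two points feels only one side of $D$.

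Constants $c,c_1,\dots$ are positive and finite and may change from line to line. They may depend on $a_1,a_2$ unless they are called absolute.

\section{Pairs of solutions}\label{s-pairs}

\begin{lemma}\label{limits}
Let $(X^n,Y^n)$ be pairs whose parameters and initial laws converge. We allow the equation for each of $X^n,Y^n$ to contain an additional adapted step process with non-decreasing coordinates, whose total size tends to $0$ in probability. Then the sequence is tight and every limit point is a pair for the limiting parameters. In particular, if pathwise uniqueness holds in the limit and the initial points tend to $0$, then $Y^n-X^n\to0$ locally uniformly, in probability.
\end{lemma}

\begin{proof}
The bounds \eqref{osc} remain true with the additional terms. They give tightness of the local times, and hence of the solutions, with continuous limits. The equation and the conditions on where the local times grow are preserved by locally uniform convergence. Independence of the future increments of $B$ from the past of all the processes is preserved by weak convergence.
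\end{proof}

\begin{lemma}\label{law}
The law of a pair up to time $\zeta$ is determined by its initial law. Consequently the stopped pair is strong Markov and satisfies Brownian scaling.
\end{lemma}

\begin{proof}
Suppose $X_0\ne0$. By (K3), $X$ is a measurable function of $(X_0,B)$ until it hits $0$, and by (K1) the law of $(B,Y)$ is determined. So the law of the pair is determined up to that time. If $Y$ is then not at $0$, condition on the past and exchange the roles of $X$ and $Y$. If the successive times accumulate at a finite time, both points are at $0$ at that time.
\end{proof}

Let $Q_x(B,\cdot)$ be the conditional law, given $B$, of a solution started at $x$. If $X$ and $Y$ are sampled independently from $Q_x(B,\cdot)$ and $Q_y(B,\cdot)$, then $(X,Y)$ is a pair, by the argument of Yamada and Watanabe \cite{YW}. When $x=y=0$ we call it the \emph{canonical pair}. Its law is invariant under Brownian scaling.

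\begin{lemma}\label{canon}
(i) Pathwise uniqueness, the existence of a strong solution from $0$, and the a.s.\ equality of the two members of the canonical pair are equivalent. If they fail, there is a pair from $(0,0)$ whose members a.s.\ differ on every interval $[0,t]$.

(ii) Let $\tau>0$ be a predictable time for the canonical pair, with $X_\tau=Y_\tau=0$ on $\{\tau<\infty\}$. On this event, given the past, the pair shifted by $\tau$ is again canonical.
\end{lemma}

\begin{proof}
(i) Each of the three statements is equivalent to $Q_0(B,\cdot)$ being a.s.\ a point mass. Suppose they fail. For the canonical pair, the probability that $X=Y$ on $[0,t]$ does not depend on $t$, so it is less than $1$. Hence the event that $X$ and $Y$ differ on every $[0,t]$ has positive probability. It belongs to $\calF_{0+}$, and after conditioning on it we still have a pair.

(ii) Let $\calH_t$ be generated by the whole path of $B$ and by $X,Y$ up to time $t$. For bounded functionals $F=F(X)$ and $G=G(Y)$, conditional independence gives
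\[\E[FG\mid\calH_t]=\E[F\mid\calH_t]\,\E[G\mid\calH_t].\]
The right-continuous versions of the three martingales satisfy this identity for all $t$. Taking left limits at $\tau$, we see that $X$ and $Y$ are conditionally independent given $\calH_{\tau-}$. This $\sigma$-field is generated by the paths up to $\tau$ and by $B'=B_{\tau+\cdot}-B_\tau$. By (K1), the conditional law of each shifted solution given $\calH_{\tau-}$ is $Q_0(B',\cdot)$.
\end{proof}

\section{Crossing the quadrant}\label{s-cross}

In polar coordinates, let
\begin{equation}\label{def-f}
f_q=r^q\cos(q\theta-\theta_1),\qquad g_q=r^q\cos\big(q(\tfrac\pi2-\theta)-\theta_2\big).
\end{equation}
These functions are harmonic. Away from $0$ we have $\bv_d\cdot\nabla f_q=0$ on $\Gamma_d$ and $\bv_u\cdot\nabla g_q=0$ on $\Gamma_u$. Let $\calQ$ be the open interval of $q$ with $|q\pi/2-\theta_i|<\pi/2$ for $i=1,2$. It contains $0$ and $\alpha$. For $q\in\calQ$ both functions are comparable to $r^q$ on $D$.

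\begin{lemma}\label{onecross}
Let $X_0=x\notin\Gamma_u$, let $\sigma$ be the hitting time of $\Gamma_u$, and let $q\in\calQ$. Then $\sigma<\infty$ and $X_\sigma\ne0$ a.s., and
\[\E\sup_{t\le\sigma}|X_t|^q\le c|x|^q,\qquad \E f_q(X_\sigma)=f_q(x).\]
The same holds for $\Gamma_d$ and $g_q$.
\end{lemma}

\begin{proof}
Before $\sigma$, $f_q(X)$ is a positive local martingale. Hence $\P(\sup_{t<\sigma}|X_t|^q\ge K|x|^q)\le c/K$. Taking $q$ of either sign, we see that $|X|$ is bounded away from $0$ and $\infty$ before $\sigma$. The quadratic variation of $f_q(X)$ is finite and $|\nabla f_q|=|q|r^{q-1}$, so $\sigma<\infty$. The tail bound for an exponent of slightly larger modulus gives the moment bound. Optional stopping then applies.
\end{proof}

Suppose $X_0=(0,r_0)$ with $r_0>0$. A \emph{round} consists of a crossing to $\Gamma_d$ followed by a crossing back to $\Gamma_u$. Let $\tau_0=0$, let $\tau_n$ be the end of the $n$th round, and put
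\[r_n=|X_{\tau_n}|,\qquad A_n=r_n/r_{n-1},\qquad S_n=\sup_{\tau_{n-1}\le t\le\tau_n}|X_t|/r_{n-1}.\]
By scaling, the rounds are i.i.d.\ after division by their starting heights. We omit the subscript for a generic round. Lemma \ref{onecross} shows that $S$ has a finite moment of some positive order, and that for $q\in\calQ$
\begin{equation}\label{def-Lambda}
\Lambda(q):=\E A^q=\frac{\cos\theta_1\cos\theta_2}{\cos(q\pi/2-\theta_1)\cos(q\pi/2-\theta_2)}.
\end{equation}
The function $\log\Lambda$ is strictly convex and vanishes at $0$ and $\alpha$. Differentiating at these points gives
\begin{equation}\label{means}
\E\log A=-\mu,\qquad \E[A^\alpha\log A]=\mu.
\end{equation}

Let $I$ be the segment joining $(0,1)$ to $(1/a_2,0)$.

\begin{proposition}\label{round}
There are a constant $K_0\ge1$ and random variables $m_n\in(0,1/4]$, given by a fixed function of the rescaled $n$th round, such that the following hold.

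(i) $\E m^{-s}<\infty$ for some $s>0$. Each local time of $X$ grows by at least $m_nr_{n-1}$ during the $n$th round.

(ii) Let $Y$ be any continuous solution with the same driving path. If $\Delta_{\tau_{n-1}}\in eI$ for a real number $e$ with $|e|<m_nr_{n-1}$, then $\Delta_{\tau_n}\in a_1a_2eI$, and $|\Delta|\le K_0|e|<|X|$ throughout the round.
\end{proposition}

\begin{proof}
Consider a crossing from one side $\Gamma$ to the other side $\Gamma'$. Let $\sigma$ be the first time in it that $X$ is within $\eps$ of $\Gamma'$. Call the crossing \emph{$\eps$-clean} if the local time on $\Gamma$ grows by at least $\eps$ before $\sigma$, and $X$ stays at distance more than $\eps$ from $\Gamma$ from $\sigma$ to the end of the crossing. This property persists when $\eps$ is decreased.

Suppose the crossing starts at distance $1$ from the origin and $\eps$ is small. By the gambler's ruin estimate, the first requirement fails with probability at most $c\eps$. By Lemma \ref{onecross}, $|X_\sigma|\ge\sqrt\eps$ except with probability $c\eps^{c_1}$. In that case $X$ hits $\Gamma'$ before moving a distance $\sqrt\eps/2$, except with probability $c\sqrt\eps$. So the crossing is $\eps$-clean except with probability $c\eps^{c_2}$. A bound of the same form holds for the second crossing of a round, by scaling, since its starting point is within $\sqrt\eps$ of $0$ with probability at most $c\eps^{c_1}$.

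Let $K_0$ be the largest norm of a point of $I$, of $a_1a_2I$, or of the segment $I'$ from $(0,1)$ to $(a_1,0)$. Let $K_0m$ be the supremum of those $\eps\le1/4$ for which both crossings of the rescaled round are $\eps$-clean. Then (i) holds.

For (ii), choose $\eps>K_0|e|$ such that both crossings are $\eps$-clean. While $|\Delta|<\eps$, the point $Y$ can touch a side only when $X$ is within $\eps$ of that side. Thus until the first time $\sigma$ only $\Gamma_u$ acts. During this time $X^1$ and $Y^1$ are one-dimensional reflections of the same path, so $\Delta$ slides along $eI$ towards $(0,e)$. It arrives before $\sigma$, because the local time of $X$ grows by at least $\eps$. Between the two times $\sigma$ only $\Gamma_d$ acts, and in the same way $\Delta$ slides along $eI'$ and arrives at $(a_1e,0)$. After that only $\Gamma_u$ acts, and $\Delta$ stays on $a_1a_2eI$. In particular $|\Delta|\le K_0|e|<\eps$ throughout. Finally, $X$ is never within $\eps$ of both sides.
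\end{proof}

The next estimate will be used three times.

\begin{lemma}\label{green}
Let $\Pi_n$ be obtained from $\Pi_0\ge0$ by multiplying by $n$ i.i.d.\ non-negative factors that are not a.s.\ equal to $1$. Let $N=\inf\{n\ge0:\Pi_n>R\}$. For each $s>0$,
\[\E\sum_{n<N}\Pi_n^s\le cR^s,\]
where $c$ does not depend on $\Pi_0$ or $R$.
\end{lemma}

\begin{proof}
Take $R=1$ and let $\xi$ be a factor. For at least one $t\in\{s/2,s\}$ we have $\E\xi^t\ne1$, and it suffices to bound the sum with exponent $t$. If $\E\xi^t<1$, sum a geometric series. Otherwise choose $K\ge1$ with $\vartheta=\E(\xi\wedge K)^t>1$. On $\{n<N\}$ the conditional expectation of $(\Pi_{n+1}\wedge K)^t$ is at least $\vartheta\Pi_n^t$. Summing gives $(\vartheta-1)\E\sum_{n<N}\Pi_n^t\le K^t$.
\end{proof}

\section{The case $\alpha\le0$}\label{s-neg}

In this section $\mu\le0$. Theorem \ref{T1} follows from (K4) and the next two propositions.

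\begin{proposition}
If $\alpha\le0$ and $\log\beta>-\mu$, then pathwise uniqueness fails.
\end{proposition}

\begin{proof}
For $y\in[1,2]$ let $X^y$ be the solution started at $(0,y)$, all driven by the same $B$. By (K2) and (K3), $X^y$ is defined for all time for almost every $(y,\omega)$. Let $R>2$, and let $N$ be the first $n$ for which the rounds of $X^y$ have $r_n>R$. It is finite by \eqref{means}. Call $y$ \emph{good} if
\begin{equation}\label{good}
\tau_N\le TR^2\qquad\text{and}\qquad \delta R\beta^{j-N}<m_{j+1}r_j\quad\text{for all }j<N.
\end{equation}

\emph{Step 1.} We choose $\delta$ and $T$, independent of $y$ and $R$, so that $y$ is good with probability at least $1/2$.

Since $(\log\Lambda)'(0)=-\mu<\log\beta$, there are small $0<s<t$ with $\Lambda(t)<\beta^s$ and $\E[m^{-s}A^t]<\infty$. If the second condition in \eqref{good} fails at $j$, then with $i=N-j$ we have both $m_{j+1}r_j\beta^i\le\delta R$ and $r_{j+i}>R$. Hence the probability that it fails is at most
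\[
\E\sum_{j<N}\sum_{i\ge1}\Big(\frac{\delta R}{m_{j+1}r_j\beta^i}\Big)^s\Big(\frac{r_{j+i}}R\Big)^t
=\delta^s\,\E[m^{-s}A^t]\,\sum_{i\ge1}\frac{\Lambda(t)^{i-1}}{\beta^{is}}\;\E\sum_{j<N}\Big(\frac{r_j}R\Big)^{t-s}.
\]
By Lemma \ref{green} this is at most $c\delta^s$. The same lemma gives, for small $s$,
\[\P\Big(\sup_{t\le\tau_N}|X^y_t|>KR\Big)\le\E\sum_{j<N}\Big(\frac{S_{j+1}r_j}{KR}\Big)^s\le cK^{-s}.\]
Since $|X^y|\ge B^2$, the level $KR$ is exceeded before time $TR^2$ with probability close to $1$ when $T$ is large. It is now enough to choose $\delta$, $K$ and $T$, in that order.

\emph{Step 2.} Suppose pathwise uniqueness holds. Let $y'$ be uniform on $[1,2]$ and independent of $B$. Put $c_0=\operatorname{dist}(0,I)$, and let $F$ be the random set of $y\in[1,2]$ such that
\[\sup_{t\le TR^2}|X^y_t-X^{y'}_t|\le c_0\delta R/8.\]
Write $F^c=[1,2]\setminus F$, and $|\cdot|$ for Lebesgue measure. By scaling and Lemma \ref{limits}, $\E|F^c|\to0$ as $R\to\infty$.

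Let $y\in F$ be good, and put $\varrho=\delta R\beta^{-N}$. Then $\varrho<m_1r_0\le1/2$. If $|w|\le\varrho$, then \eqref{good} and Proposition \ref{round} give
\[|X^{y+w}_{\tau_N}-X^y_{\tau_N}|\ge c_0|w|\beta^N.\]
So $y+w\in F$ is possible only when $|w|\le\varrho/4$. One of $[y-\varrho,y]$ and $[y,y+\varrho]$ lies in $[1,2]$, and therefore the Hardy--Littlewood maximal function of $\bone_{F^c}$ is at least $3/8$ at $y$. By the maximal inequality, the set of all good $y$ has measure at most $c|F^c|$. Taking expectations and letting $R\to\infty$ contradicts Step 1.
\end{proof}

\begin{proposition}
If $0<\log\beta\le-\mu$, then pathwise uniqueness holds.
\end{proposition}

\begin{proof}
Let $(X,Y)$ be the canonical pair and fix $\delta\in(0,1)$. For $n\in\mathbb Z$ let $\sigma_n$ be the first time $|X|=2^n$, and let $E_n=\{|\Delta_{\sigma_n}|>\delta2^n\}$. By scaling the sequence $(\bone_{E_n})$ is stationary. It suffices to show that $\P(E_0)=0$ for every $\delta$. Indeed, then $X$ and $Y$ agree at each $\sigma_n$, they agree afterwards by (K2) and (K3), and $\sigma_n\to0$ as $n\to-\infty$.

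\emph{Step 1.} For $k\ge1$ let $\mathcal N_k$ be the number of consecutive indices $n=k,k+1,\dots$ for which $E_n$ fails. We use Kac's argument. The events $E_{-n}\cap E_{-n+1}^c\cap\dots\cap E_0^c$, $n\ge1$, are disjoint. Decomposing according to the last $i<k$ for which $E_i$ holds, we get
\begin{equation}\label{kac}
\E[\mathcal N_k;E_0]\le\sum_{i=0}^{k-1}\sum_{n>i}\P(E_i\cap E_{i+1}^c\cap\dots\cap E_n^c)\le k.
\end{equation}

\emph{Step 2.} Let $Z_j$ be a random walk with increments $\log A_j-\log\beta$. Put $\eta_j=\log(K_0/(\delta m_j))$ and
\[J=\inf\{j\ge0: Z_j\le\eta_{j+1}\}.\]
We claim that there is $w_0$ such that $\E J=\infty$ whenever $Z_0\ge w_0$.

The increments have mean $-\mu-\log\beta\ge0$. Centering them can only decrease $J$, so assume the mean is zero. The increments and the $\eta_j$ have exponential tails. Brownian motion rises by $1$ before it falls by $4/5$ with probability $4/9$. So by Donsker's theorem there are $c_1,c_2,w_0$ such that for every $w\ge w_0$ the following has probability at least $1/3$: the walk rises by $w$ before it falls by $4w/5$, this takes between $c_1w^2$ and $c_2w^2$ steps, and $\eta_j<w/5$ in all these steps. Apply this successively with $w=w_0,2w_0,\dots,2^iw_0$. We obtain $\P(J\ge c_14^iw_0^2)\ge3^{-i-1}$ for every $i$, which proves the claim.

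\emph{Step 3.} Suppose $\P(E_0)>0$. For any $L$, the following has positive conditional probability after time $\sigma_0$. First $B^2$ rises by $L$, without falling more than $1$ below its initial value, while $B^1$ moves by at most $1$. Then $B^1$ falls until both points are on $\Gamma_u$, while $B^2$ moves by at most $1$. By \eqref{osc}, the first stage changes $\Delta$ by a bounded amount. In the second stage only $\Gamma_u$ acts. At its end $\Delta=(0,e)$, where $|e|\le c(1+|\Delta_{\sigma_0}|)$, and $|X|\ge L-1$.

Taking $L$ large, we find an integer $k$, a stopping time $\tau_0$, and an event $F\in\calF_{\tau_0}$ of positive probability, with $F\subset E_0\cap\{\tau_0\le\sigma_k\}$, on which
\[X_{\tau_0}=(0,r_0),\qquad\Delta_{\tau_0}=(0,e),\qquad\log(r_0/|e|)\ge w_0.\]
If $e=0$, the points stay together and $\mathcal N_k=\infty$. Otherwise count rounds from $\tau_0$ and put $Z_j=\log(r_j/(\beta^j|e|))$. For $j<J$ we have $K_0\beta^j|e|<\delta m_{j+1}r_j$. By Proposition \ref{round} and induction, $|\Delta|\le\delta r_j$ on $[\tau_j,\tau_{j+1}]$ for each $j<J$. Since $|X|\le2^n$ up to time $\sigma_n$, the event $E_n$ fails whenever $\tau_0\le\sigma_n<\tau_J$. Moreover $r_j\ge\beta^j|e|$ for $j<J$. So if $J\ge1$,
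\[\mathcal N_k\ge\log_2(\beta^{J-1}|e|)-k.\]
By Step 2, $\E[\mathcal N_k\mid\calF_{\tau_0}]=\infty$ on $F$. This contradicts \eqref{kac}.
\end{proof}

\section{Local time at the corner}\label{s-corner}

From now on $a:=a_1>b>0$, so that $0<\alpha<1$ and $\beta=ab$. Let $h=f_\alpha=g_\alpha$. This function satisfies both boundary conditions, so $h(X)$ is a local martingale while $X\ne0$. Hence $h(X)\vee\eps$ is a submartingale for each $\eps>0$, the integrability coming from \eqref{osc}. Letting $\eps\to0$, we see that $h(X)$ is a submartingale. Its increasing part $\ell^X$ is continuous and grows only when $X=0$. Moreover
\begin{equation}\label{ell-bound}
\E\ell^X_t\le\E h(X_t)\le c(|X_0|+\sqrt t)^\alpha.
\end{equation}

For a pair, put
\begin{equation}\label{def-H}
H=h(X)+h(Y),\qquad\ell=\ell^X+\ell^Y,\qquad T_R=\inf\{t:H_t=R\}.
\end{equation}
We have $T_R<\infty$ a.s.\ when $H_0\le R$, and optional stopping gives
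\begin{equation}\label{mass}
R\,\P(T_R<\zeta)=H_0+\E\,\ell(T_R\wedge\zeta).
\end{equation}
Let $\Phi(R)$ be the supremum of $\P_{x,y}(T_R<\zeta)$ over all states with $H=1$. By Lemma \ref{law} we have $\Phi(RR')\le\Phi(R)\Phi(R')$, and by \eqref{mass} we have $1/R\le\Phi(R)\le1$. Since $\Phi$ is also monotone, $\log\Phi(R)/\log R$ converges to a limit in $[-1,0]$. Now $H$ is comparable to $(|X|+|Y|)^\alpha$. Hence the limit \eqref{def-gamma} exists, $0\le\gamma\le\alpha$, and
\begin{equation}\label{Phi}
\Phi(R)=R^{-\gamma/\alpha+o(1)}.
\end{equation}

\section{Following the difference}\label{s-steps}

Recall that $\bv_d=(-a,1)$ and $\bv_u=(1,b)$. Two distinct points can be named $V$ and $W$ in such a way that
\[W-V=\lambda\bv_u-\kappa\bv_d\qquad\text{or}\qquad W-V=\lambda\bv_d+\kappa\bv_u,\]
with $\lambda>0$ and $\kappa\ge0$. Let $\lambda_t,\kappa_t$ be these coordinates at time $t$, and let $T$ be the first time $\lambda_t=0$. We call $[0,T]$ a \emph{$u$-step} in the first case and a \emph{$d$-step} in the second, and we call $\lambda$ its \emph{budget}. Put $\lambda'=\kappa_T$. We write $M^{V,d}$ for the local time of $V$ on $\Gamma_d$, and so on.

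In a $u$-step,
\[W-V=(\lambda_t+a\kappa_t,\;b\lambda_t-\kappa_t),\qquad\kappa_t=\kappa_0+M^{V,d}_t-M^{W,d}_t.\]
Thus $\kappa$ decreases only when $W^2=0$, and at such times $\kappa_t=V^2_t+b\lambda_t$. It increases only when $V^2=0$, and at such times $\kappa_t\le b\lambda_t$. It follows that $\kappa\ge0$ throughout. Hence $W$ does not touch $\Gamma_u$ before $T$, and $\lambda_t=\lambda-M^{V,u}_t$. Considering the last time $W$ is on $\Gamma_d$, we also get
\begin{equation}\label{u-step}
\min\Big(\kappa_0+M^{V,d}_T,\ \inf_{t\le T}(V^2_t+b\lambda_t)\Big)\le\lambda'\le\max(\kappa_0,b\lambda).
\end{equation}
At time $T$ we have $V\in\Gamma_u$ and $V-W=\lambda'\bv_d$. If $\lambda'>0$, a $d$-step begins, with the names $V$ and $W$ exchanged.

In a $d$-step,
\[W-V=(\kappa_t-a\lambda_t,\;\lambda_t+b\kappa_t),\qquad\kappa_t=\kappa_0+M^{W,u}_t-M^{V,u}_t.\]
Now $\kappa$ decreases only when $V^1=0$, and then $\kappa_t\ge a\lambda_t$. It increases only when $W^1=0$, and then $\kappa_t\le a\lambda_t$. So $W$ does not touch $\Gamma_d$ before $T$, we have $\lambda_t=\lambda-M^{V,d}_t$, and
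\begin{equation}\label{d-step}
\min\Big(\kappa_0+M^{W,u}_T,\ a\inf\{\lambda_t:t\le T,\ V_t\in\Gamma_u\}\Big)\le\lambda'\le\max(\kappa_0,a\lambda).
\end{equation}
At time $T$ we have $V\in\Gamma_d$ and $W-V=\lambda'\bv_u$. If $\lambda'>0$, a $u$-step begins, with the same names.

Steps that begin in one of these two ways are called \emph{full}. Thus a full $u$-step starts with $\kappa_0=0$ and $V\in\Gamma_d$, and a full $d$-step starts with $\kappa_0=0$ and $W\in\Gamma_u$. If some step ends with $\lambda'=0$, the points have met and stay together until $\zeta$. In any four consecutive steps each point visits both sides, so steps can accumulate at a finite time only if that time is $\zeta$.

\begin{lemma}\label{steplocal}
A step with budget $\lambda$ is a.s.\ finite, and $\E\ell_T\le c\lambda^\alpha$.
\end{lemma}

\begin{proof}
By scaling there is $t_0$ such that, for a solution started at $0$, both local times exceed $\lambda$ at time $t_0\lambda^2$ with a probability $c_1>0$ that does not depend on $\lambda$. Only $V$ can visit $0$ before $T$. Cover its visits by successive intervals of length $t_0\lambda^2$, each starting at a visit. In each of them the step ends with conditional probability at least $c_1$. By \eqref{ell-bound}, each contributes at most $c\lambda^\alpha$ to $\E\ell_T$. Finiteness follows from (K2).
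\end{proof}

We next bound the probability that a step nearly cancels the difference.

\begin{lemma}\label{tails}
Suppose $a>b\ge1$ and $0<\eps<1$. The constants below are absolute.

(i) In a $u$-step, $\P\big(\inf_{t\le T}(V^2_t+b\lambda_t)\le\eps b\lambda\big)\le c\eps^{1/8}$.

(ii) In a $d$-step, let $U_t=V_t+\lambda_t\bv_d$. Then $\P\big(\inf_{t\le T}|U_t|\le\eps|U_0|\big)\le c\eps^{1/8}$.

(iii) A solution started at $(x,0)$ reaches $\Gamma_u$ before $M^d$ exceeds $m$ with probability at most $2am/x$.
\end{lemma}

\begin{proof}
(i) Put $\bar\lambda_t=\lambda_t+\eps\lambda$ and
\[F_t=\bar\lambda_t^{-1/8}\arctan\frac{V^1_t+(1+b)\bar\lambda_t}{V^2_t},\]
where the arctangent is $\pi/2$ if $V^2_t=0$. This is harmonic as a function of $V_t$. In It\^o's formula the coefficient of $dM^{V,d}$ is negative. With $\xi=V^2_t/((1+b)\bar\lambda_t)$, the coefficient of $dM^{V,u}$ is
\[\bar\lambda_t^{-9/8}\Big(\frac18\arctan\frac1\xi-\frac b{1+b}\cdot\frac{1+\xi}{1+\xi^2}\Big).\]
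This is negative too, since $\arctan(1/\xi)\le\frac\pi2\frac{1+\xi}{1+\xi^2}$ and $b\ge1$. So $F$ is a positive supermartingale on $[0,T]$, and $F_0\le\frac\pi2\lambda^{-1/8}$. On the event in question, $F$ reaches the value $\frac\pi4(2\eps\lambda)^{-1/8}$. The maximal inequality gives (i).

(ii) We have $U=U_0+B+\bv_uM^{V,u}$ and $U^2=V^2+\lambda_t\ge0$. When $V\in\Gamma_u$ we have $U^1=-a\lambda_t\le0$, so the argument of $U$ is in $[\pi/2,\pi]$. On the closed upper half plane, consider the harmonic function
\[F=r^{-1/8}\cos(3\pi/8-\theta/8),\]
which is comparable to $r^{-1/8}$. Its derivative along $\bv_u$ is a negative multiple of $\cos(3\pi/8+\arctan b-9\theta/8)$. For $b\ge1$ and $\theta\in[\pi/2,\pi]$ the angle here lies in $[-\pi/2,5\pi/16]$. Hence $F(U)$ is a positive local supermartingale, and (ii) follows.

(iii) We may assume $am\le x/2$. Then the event requires $B^1$ to fall by $x/2$ before $B^2$ falls by more than $m$. This has probability $\frac2\pi\arctan(2m/x)$.
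\end{proof}

\begin{remark}\label{nomeet}
Suppose $b\ge1$ and the first step has $\kappa_0>0$. Then a.s.\ every step ends with $\lambda'>0$. Indeed, by Lemma \ref{tails}(i),(ii), a.s.\ $V_T\ne0$ in each step. So the second entries of the minima in \eqref{u-step} and \eqref{d-step} are positive. In a full step the first entries are positive as well, since the relevant point starts on the relevant side, away from the origin.
\end{remark}

\begin{proposition}\label{growth}
Suppose $a>b\ge1$. Consider a full $u$-step with budget $\lambda$ and $V_0=(y,0)$, $y>0$. Put $\Sigma=\min(y,\sqrt b\,\lambda)$, and let $\Sigma''$ be the same quantity for the next $u$-step. Then for $0<\eps\le1/16$,
\[\P(\Sigma''<\eps^2\sqrt b\,\Sigma)\le c\eps^{1/16},\]
where $c$ is absolute.
\end{proposition}

\begin{proof}
The $u$-step ends with $V$ at a point $(0,y')$, and $V$ must reach $\Gamma_u$ during the step. By \eqref{u-step} and Lemma \ref{tails}(i),(iii), except with probability $c\eps^{1/8}$,
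\begin{equation}\label{g1}
y'\ge\eps b\lambda,\qquad a\lambda'\ge\eps\min(y,b\lambda).
\end{equation}

Now restart time and consider the following $d$-step. It has budget $\lambda'$ and $U_0=W_0=(0,y')$. It ends with $V=U=(y'',0)$ and a new budget $\lambda''$. We claim that, except with conditional probability $c\eps^{1/16}$,
\begin{equation}\label{g2}
y''\ge\eps y',\qquad\lambda''\ge\eps\min(y',a\lambda').
\end{equation}
By Lemma \ref{tails}(ii) we may discard the event that $|U|$ falls below $\sqrt\eps\,y'$. This gives the first inequality.

For the second we use \eqref{d-step}. Since $0=U^2_T\ge y'+B^2_T$, the step lasts at least until $B^2$ hits $-y'$. Also $M^{W,u}_T\ge-\min_{t\le T}B^1_t$. Hence $\P(M^{W,u}_T<\eps y')\le\eps$. Next let $m=\eps\min(y',a\lambda')/a$. At the first time the remaining budget equals $m$, the point $V$ is on $\Gamma_d$. If $|U|\ge\sqrt\eps\,y'$ at that time, then
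\[|V|\ge|U|-2am\ge\sqrt\eps\,y'/2.\]
By Lemma \ref{tails}(iii), $V$ then returns to $\Gamma_u$ during the step with probability at most $4\sqrt\eps$. If it does not return, the second entry in \eqref{d-step} is at least $am$. This proves \eqref{g2}.

Together, \eqref{g1} and \eqref{g2} give $y''\ge\eps^2\sqrt b\,\Sigma$ and $\lambda''\ge\eps^2\Sigma$.
\end{proof}

\section{Renewals}\label{s-renew}

For $K\ge1$ let
\[\calC_K=\{(x,y)\in D^2:0<|x|+|y|\le K|x-y|\}.\]
A state in which exactly one point is at the origin belongs to $\calC_1$. Let $\nu$ be the law of $(Z,Z+(0,1))$, where $Z$ is uniform on $[1,2]^2$.

\begin{lemma}\label{trial}
For each $K$ there is $c>0$, locally uniform in $(a,b)$, with the following property. Let a pair start at $(x,y)\in\calC_K$, with $g=|x-y|$. After adjoining an independent uniform variable, there is an event $E$, determined at time $2g^2$, such that $\P(E)\ge c$ and the following hold on $E$.
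\begin{itemize}
\item $\zeta>2g^2$, and at time $2g^2$ we have $\Delta=(0,d)$ with $cg\le d\le g/c$.
\item Given $E$ and $d$, the state at that time has the law $\nu$ dilated by $d$.
\item If $|x|\ge g/K$, then $X$ has not visited $0$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $g=1$. The possible starting states then form a compact set. Fix one of them. We describe a polygonal driving path on $[0,1]$.

The path first moves far in the direction $(1,1)$. If $B$ follows it within $\eps$, then by \eqref{osc} the local times gained are $O(\eps)$. So $\Delta$ changes by $O(\eps)$, and a point that does not start near $0$ avoids $0$. At least one of $\Delta^1+a\Delta^2$ and $\Delta^2-b\Delta^1$ is non-zero. These quantities are unchanged by reflection on $\Gamma_d$ and on $\Gamma_u$, resp. The path next presses both points against the corresponding side, far from the other side. This leaves $\Delta$ non-zero and parallel to that side. Each further pressing against the opposite side multiplies the non-zero coordinate by $a$ or by $-b$. After at most three of them we have $\Delta=(0,d)$ with $d>0$. Finally the path moves both points into the interior.

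Only one side acts during each pressing. So the outcome persists, with a nearby value of $d$, for all driving paths in a thin tube and all nearby starting states and parameters. By compactness, with probability at least $c$ we have at time $1$ that $\Delta=(0,d)$, that $c\le d\le1/c$, and that $X$ lies in a fixed compact subset of the interior of $D$.

The transition density of Brownian motion killed on $\partial D$ is bounded below on compact subsets of the interior. Therefore, given the past at time $1$, the law of $X_2$ on the event of no further boundary contact dominates a fixed multiple of the uniform law on $[d,2d]^2$. Use the independent variable to select exactly this part.
\end{proof}

We call the procedure of Lemma \ref{trial} a \emph{trial}, and $E$ its \emph{success}. A \emph{rule} prescribes non-overlapping trials, begun at stopping times before $\zeta$, for a pair started from $\nu$. Let $\rho$ be the end of the first successful trial and let $\Xi=|\Delta_\rho|$. If there is no success, put $\rho=\infty$ and $\Xi=0$. After a success we may apply the same rule again, rescaled. By Lemmas \ref{law} and \ref{trial}, the distance after $n$ successes is a product $\Pi_n$ of $n$ independent copies of $\Xi$.

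\begin{lemma}\label{super}
If $\E\Xi^\alpha>1$ for some rule, then there is $p<\alpha$ such that
\[\P_\nu(\sup_n\Pi_n>R)\ge cR^{-p}\qquad\text{for }R\ge1.\]
In particular $\gamma<\alpha$.
\end{lemma}

\begin{proof}
Choose $L>1$ and $p\in(0,\alpha)$ with $\E(\Xi\wedge L)^p>1$. Form the product of the factors truncated at $L$, and stop it when it exceeds $R$. Its $p$th power is a submartingale bounded by $(LR)^p$. The truncated factors are not a.s.\ equal to $1$, so the limit is $0$ unless the product has exceeded $R$. Hence $1\le(LR)^p\,\P_\nu(\sup_n\Pi_n>R)$.
\end{proof}

\begin{remark}\label{visit}
Under $\P_\nu$ the first step is a $d$-step with $V=X$, budget $1/(1+\beta)$ and $\kappa_0>0$. With positive probability $X$ hits $0$ during this step, with $\Delta$ still close to $(0,1)$. To see this, move $X$ through the interior to a point near $0$, and then use (K2) and scaling. After such a visit $h(X)$ becomes positive before $\zeta$, so $\E_\nu\ell(\zeta)>0$. By Lemma \ref{trial}, it follows that
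\begin{equation}\label{positive}
\E_{x,y}\,\ell(\zeta)>0\qquad\text{whenever }x\ne y.
\end{equation}
\end{remark}

\begin{proposition}\label{smallgap}
Let $\sigma=\inf\{t:|\Delta_t|\ge\delta\}$. For every pair, $\E\,\ell(\zeta\wedge\sigma)\le c\delta^\alpha$.
\end{proposition}

\begin{proof}
Begin a trial whenever none is in progress and exactly one point is at $0$. Such trials cannot accumulate before $\zeta$, so before $\zeta$ the process $\ell$ grows only during trials. By \eqref{ell-bound}, a trial begun at distance $g$ contributes at most $cg^\alpha$ in conditional mean. With conditional probability at least $c$ it succeeds and leaves a distance $d\ge cg$. Therefore
\[\E\,\ell(\zeta\wedge\sigma)\le c\,\E\sum d^\alpha,\]
where the sum is over the successful trials begun before $\sigma$.

The distances left by the successive successes are obtained from the first one by multiplying by i.i.d.\ copies of $\Xi$. Those in the sum form an initial segment of this sequence, and all are at most $\delta/c$. Finally, $\Xi$ is not a.s.\ equal to $1$. Indeed, since $\beta>1$, repeated pressings can make $|\Delta|$ as large as we like before the first trial, and then Remark \ref{visit} and Lemma \ref{trial} apply. The result now follows from Lemma \ref{green}.
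\end{proof}

\section{The criterion}\label{s-crit}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Step 1. If pathwise uniqueness fails, then $\gamma<\alpha$.}

Let $(X,Y)$ be the canonical pair, and let $\nu_R$ be the law of its position at time $T_R$. By scaling, the $\nu_R$ are dilations of $\nu_1$. By Lemma \ref{canon}(i) and (K1), there is a fixed time at which, with positive probability, the two points are distinct and in the interior. With positive probability $B$ then carries them far out, with no boundary contact, until $H$ first reaches some integer level. So $\nu_1$ gives positive mass to $\{x\ne y\}$.

Let $\zeta'$ be the first time after $T_1$ at which $X=Y=0$, and let $R>1$. By Lemma \ref{canon}(ii), the position at $T_R$ has law $\nu_R$ conditionally on $\{\zeta'<T_R\}$. It also has law $\nu_R$ unconditionally. Hence it has law $\nu_R$ conditionally on $\{T_R<\zeta'\}$. By Lemma \ref{law}, the function $\phi(R)=\P_{\nu_1}(T_R<\zeta)$ therefore satisfies $\phi(RR')=\phi(R)\phi(R')$.

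By \eqref{mass} and \eqref{positive} we have $R\phi(R)>1$ for some $R$. Since $\Phi(R^n)\ge\phi(R)^n$, we conclude from \eqref{Phi} that $\gamma<\alpha$.

\emph{Step 2. If pathwise uniqueness holds, then $\gamma=\alpha$.}

Let $z_n$ be any states for which $H$ has values $\eps_n\to0$, $\eps_n>0$. We will show that
\begin{equation}\label{half}
\P_{z_n}(T_2<\zeta\mid T_1<\zeta)\to1/2.
\end{equation}
By scaling, this gives $\Phi(2R)\le(\frac12+o(1))\Phi(R)$ as $R\to\infty$, and hence $\gamma=\alpha$.

Run a pair from $z_n$. Each time it reaches $(0,0)$ before $T_1$, let it jump back to $z_n$ and start afresh. After $T_1$ make no further jumps. By \eqref{mass}, each attempt reaches level $1$ with probability at least $\eps_n$. So the expected total size of the jumps is at most $c\eps_n^{1/\alpha-1}$, which tends to $0$ because $\alpha<1$. The times $T_2$ are tight, because $X^2\ge B^2$. By Lemma \ref{limits},
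\begin{equation}\label{close}
\sup_{t\le T_2}|\Delta_t|\to0\quad\text{in probability.}
\end{equation}

Let $\zeta'$ be the first visit to $(0,0)$ after $T_1$. The conditional probability in \eqref{half} equals $\P(T_2<\zeta')$. By \eqref{mass}, $2\P(T_2<\zeta')-1$ is the expected growth of $\ell$ on $[T_1,T_2\wedge\zeta']$. Split this interval at the first time $|\Delta|\ge\delta$. Use Proposition \ref{smallgap} on the first part and \eqref{mass} on the second. This yields
\[0\le2\P(T_2<\zeta')-1\le c\delta^\alpha+2\P\Big(\sup_{t\le T_2}|\Delta_t|\ge\delta\Big).\]
Let $n\to\infty$, use \eqref{close}, and then let $\delta\to0$.
\end{proof}

\section{Uniqueness}\label{s-uniq}

At the start of a full $u$-step we have $W=(x,b\lambda)$ with $x\ge\lambda$. A double prime will denote the value of a quantity at the start of the next $u$-step, and is $0$ if the points have met by then. By \eqref{u-step} and \eqref{d-step},
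\[\lambda'\le b\lambda,\qquad\lambda''\le a\lambda'.\]

\begin{lemma}\label{lyap}
Let $G$ be a function of the starting state of a full $u$-step, with $\lambda^\alpha\le G\le c|W|^\alpha$. If $\E G''\le\vartheta G$ for some constant $\vartheta<1$, then pathwise uniqueness holds.
\end{lemma}

\begin{proof}
Start from any state with $H=1$. Unless the points meet, a full $u$-step begins after at most two steps, and these have bounded budgets. By Lemma \ref{steplocal} and Fatou's lemma, the means of $\ell$ and $H$ at that time are bounded. So the mean of $G$ at that time is bounded. Applying Lemma \ref{steplocal} to all later steps and summing a geometric series, we get $\E\ell(\zeta)\le c$. By \eqref{mass}, $\Phi(R)\le c/R$. Thus $\gamma=\alpha$, and Theorem \ref{T2} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(iii)]
By (K4) we may assume $\beta>1$. Put $q=\alpha/2$ and $G=(\lambda x)^q$.

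During the $u$-step $W$ is reflected only on $\Gamma_d$. So $W^1$ and $W^1+aW^2$ are non-negative supermartingales. The step ends with $V=(0,y')$ and $W=(a\lambda',y'-\lambda')$. Hence
\[\E[a\lambda']\le\min(x,ab\lambda),\qquad\E y'\le x/a+b\lambda.\]
The product of the right hand sides is at most $2b\lambda x$. Since $2q\le1$, the inequalities of Jensen and Cauchy--Schwarz give
\[\E(a\lambda'y')^q\le(2b\lambda x)^q.\]

During the $d$-step the new $W$ starts at $(0,y')$ and is reflected only on $\Gamma_u$. So $g_q(W)$ is a supermartingale. Since $g_q\ge r^q\cos(q\pi/2-\theta_2)$, the conditional mean of $|W''|^q$ is at most $(y')^q/k(q)$, where
\[k(q)=\frac{\cos(q\pi/2-\theta_2)}{\cos\theta_2}=\cos\frac{q\pi}2-b\sin\frac{q\pi}2.\]
Now $G''\le(a\lambda')^q|W''|^q$, and therefore
\[\E G''\le\frac{(2b)^q}{k(q)}\,G.\]
The function $\log k(q)-q\log(2b)$ is concave on $[0,1/2]$ and vanishes at $0$. It is positive at $1/2$ if $1-b>2\sqrt b$, which is true for $b\le1/6$. It is then positive at $q=\alpha/2$, and Lemma \ref{lyap} applies.
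\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(iv)]
By (K4) it suffices to treat parameters with $\beta>1$ near a given point of $\calR$ at which $\beta=1$. All constants below are uniform near that point. Put $q=\alpha/2$ and $\Lambda=\Lambda(q)$, so that $\Lambda<1$.

During the $u$-step $f_q(W)$ is a supermartingale, and during the $d$-step $g_q(W)$ is one. At the end of the $u$-step the name $W$ passes to a point of $\Gamma_u$ at distance at most $c\lambda$. At the end of the $d$-step $W$ is within $c\lambda$ of $\Gamma_d$. The functions $f_q$ and $g_q$ are H\"older continuous of order $q$. The ratio $g_q/f_q$ on $\Gamma_u$, multiplied by the ratio $f_q/g_q$ on $\Gamma_d$, equals $\Lambda$. Hence
\begin{equation}\label{iv1}
\E f_q(W'')\le\Lambda f_q(W)+c_1\lambda^q.
\end{equation}

Choose $K$ so large that $|W|>K\lambda$ implies $(1+c_1)\lambda^q\le\frac12(1-\Lambda)f_q(W)$. Suppose $|W|\le K\lambda$. With a fixed positive probability, $B^1$ hits $-(K+1)\lambda$ before $B^2$ hits $-b\lambda/2$. By that time the $u$-step is over, and $\lambda'\le M^{V,d}_T\le b\lambda/2$ by \eqref{osc}. Thus
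\begin{equation}\label{iv2}
\E(\lambda'')^\alpha\le\beta^\alpha\big(1-c_2\bone_{\{|W|\le K\lambda\}}\big)\lambda^\alpha.
\end{equation}

Let $\eps=c_2/(2c_1)$ and $G=\lambda^\alpha+\eps\lambda^qf_q(W)$. By \eqref{iv1}, \eqref{iv2} and $\lambda''\le\beta\lambda$,
\[\beta^{-\alpha}\,\E G''\le\big(1-c_2\bone_{\{|W|\le K\lambda\}}+\eps c_1\big)\lambda^\alpha+\eps\Lambda\lambda^qf_q(W).\]
If $|W|\le K\lambda$, the coefficient of $\lambda^\alpha$ is $1-c_2/2$. If $|W|>K\lambda$, the right hand side is at most
\[(1-\eps)\lambda^\alpha+\tfrac12(1+\Lambda)\,\eps\lambda^qf_q(W).\]
In both cases $\E G''\le\beta^\alpha(1-c_3)G$. So Lemma \ref{lyap} applies when $\beta$ is close enough to $1$.
\end{proof}

\section{Non-uniqueness}\label{s-non}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
Suppose $b\ge1$. Start a pair at the beginning of a full $u$-step with $V\ne0$, and let $\Sigma_n$ be the value of $\Sigma$ at the start of the $n$th $u$-step. By Proposition \ref{growth}, given the past, $\log(\Sigma_{n+1}/\Sigma_n)$ stochastically dominates $\frac12\log b-\xi$, where $\xi$ is an integrable random variable whose law does not depend on $a$ or $b$. Choose $b_0\ge1$ with $\frac12\log b_0>\E\xi$. If $b\ge b_0$, the strong law of large numbers gives $\Sigma_n\to\infty$ a.s. Then the budgets tend to infinity, the steps do not accumulate, and $\zeta=\infty$. So $\gamma=0$, and Theorem \ref{T2} applies.
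\end{proof}

\begin{proposition}\label{critical}
If $\log\beta\ge\mu$, then there is a rule with $\E\Xi^\alpha>1$.
\end{proposition}

\begin{proof}
We have $b>1$, since otherwise $\log\beta\le a-1\le a-b<\mu$. Let $\sigma_0$ be the first time $X$ hits $0$.

\emph{Step 1. The rule.} Let $\eps>0$ be small, to be fixed in Step 2. Before $\sigma_0$ we make successive attempts, as follows. Wait for the end of a $u$-step in which $V=X$. At that time $X\in\Gamma_u$ and $\Delta=\lambda'(a,-1)$. Thus
\[\Delta\in eI,\qquad e=-(1+\beta)\lambda',\qquad|X|\ge|e|/(1+\beta).\]
Count the rounds of $X$ from this time, and put
\[\Theta_j=\beta^j|e|/r_j,\qquad N=\inf\{j\ge0:\Theta_j>\eps\}.\]
If $m_{j+1}\le\Theta_j$ for some $j<N$, abandon the attempt at the end of that round. Otherwise Proposition \ref{round} shows that at time $\tau_N$ both $|\Delta|$ and $|X|$ are comparable to $\beta^N|e|$. So for a constant $K$ depending on $\eps$, the state is in $\calC_K$ and $|X|\ge|\Delta|/K$. Run a trial at this time, and if it fails begin a new attempt.

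If $\sigma_0$ occurs outside a trial and $Y_{\sigma_0}\ne0$, run one last trial at time $\sigma_0$.

\emph{Step 2. The rule succeeds under the $h$-transform.} Put $c_*=\E_\nu h(X_0)$. On the canonical path space define $\P^h$ by
\[\P^h(F\cap\{\tau<\infty\})=c_*^{-1}\,\E_\nu[h(X_\tau);F,\ \tau<\sigma_0]\]
for stopping times $\tau$ and $F\in\calF_\tau$. Under $\P^h$ we have $\sigma_0=\infty$, and by Lemma \ref{onecross} all crossings are finite. The rescaled rounds are again i.i.d., with their original law weighted by $A^\alpha$. By \eqref{means}, $\E^h\log A=\mu>0$. By H\"older's inequality, $\E^hm^{-s}<\infty$ for some $s>0$. So $r_j\to\infty$, and by Proposition \ref{round}(i) both local times of $X$ tend to infinity.

It follows that every step is finite under $\P^h$. Indeed, if $W=X$ the step ends before $X$ has visited both sides, and if $V=X$ it ends when a local time of $X$ has grown by the budget. By Remarks \ref{nomeet} and \ref{visit} and absolute continuity, the points never meet. The steps do not accumulate, since $\sigma_0=\infty$. Hence each attempt begins after a finite wait.

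The increments of $\log\Theta_j$ have mean $\log\beta-\mu\ge0$, so $N<\infty$. By Lemma \ref{green}, the conditional probability that an attempt is abandoned is at most
\[\E^h[m^{-s}]\;\E^h\sum_{j<N}\Theta_j^s\le c\eps^s.\]
Fix $\eps$ so that this is at most $1/2$. On the success event of the trial at $\tau_N$, the point $X$ avoids $0$ and $h(X)$ changes by a bounded factor. So this trial succeeds with conditional $\P^h$-probability bounded below. Therefore $\P^h(\rho<\infty)=1$.

\emph{Step 3.} Given $\rho<\infty$ and $\Xi$, the state at time $\rho$ has the law $\nu$ dilated by $\Xi$. Hence
\[c_*\E\Xi^\alpha=\E_\nu[h(X_\rho);\rho<\infty]=c_*\P^h(\rho<\infty)+\E_\nu[h(X_\rho);\sigma_0<\rho<\infty].\]
The first term on the right is $c_*$. The second is positive, because by Remark \ref{visit} there is positive probability that $\sigma_0$ occurs during the first step and the last trial succeeds.
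\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(i)]
Fix a point of $\calR$ with $\log\beta\ge\mu$. Let $O_R$ be the event that at some time before $\zeta$
\[|\Delta|>R\qquad\text{and}\qquad|X|+|Y|<2|\Delta|.\]
After a successful trial, there is a fixed positive probability that $X$ moves through the interior until the second inequality holds, with $\Delta$ unchanged. So Proposition \ref{critical} and Lemma \ref{super} give $\P_\nu(O_R)\ge c_1R^{-p}$ for some $p<\alpha$ and all $R\ge1$.

The event $O_R$ is open in path space and depends only on the path up to $\zeta$. By Lemmas \ref{limits} and \ref{law}, its probability is lower semicontinuous in $(a,b)$. So for each $R$ we have $\P_\nu(O_R)\ge\frac12c_1R^{-p}$ in a neighborhood of the given point.

For parameters in this neighborhood use the following rule. Wait until the state is in $\calC_2$ with $|\Delta|\ge R$, and then run one trial. By Lemma \ref{trial}, $\E\Xi^\alpha\ge c_2R^{\alpha-p}$, where $c_2$ is locally uniform and does not depend on $R$. Choose $R$ large, and then the neighborhood small, so that this exceeds $1$ throughout the neighborhood. Lemma \ref{super} and Theorem \ref{T2} complete the proof.
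\end{proof}

\section{Index of notation}\label{s-index}

\noindent Functions: $f_q,g_q$ \eqref{def-f}; \ $\Lambda$ \eqref{def-Lambda}; \ $h,\Phi$ Section \ref{s-corner}.

\medskip\noindent Measures: $Q_x$ Section \ref{s-pairs}; \ $\nu$ Section \ref{s-renew}; \ $\P^h$ Section \ref{s-non}.

\medskip\noindent Parameters: $\alpha,\beta,\mu,\theta_i$ \eqref{params}; \ $a=a_1$; \ $b=-a_2$; \ $\gamma$ \eqref{def-gamma}; \ $K_0$ Proposition \ref{round}.

\medskip\noindent Processes: $M^d,M^u$ \eqref{skor}; \ $\Delta$ \eqref{def-zeta}; \ $H,\ell$ \eqref{def-H}; \ $V,W,\lambda,\kappa$ Section \ref{s-steps}.

\medskip\noindent Random variables: $\zeta$ \eqref{def-zeta}; \ $\tau_n,r_n,A_n,S_n,m_n$ Section \ref{s-cross}; \ $T_R$ \eqref{def-H}; \ $\rho,\Xi$ Section \ref{s-renew}.

\medskip\noindent Sets: $\calR$ Section \ref{s-prelim}; \ $I,\calQ$ Section \ref{s-cross}; \ $\calC_K$ Section \ref{s-renew}.

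\end{document}
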